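\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\DLR}{\mathrm{DLR}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
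\newcommand{\bw}{\mathbf{w}}

\title{Linear programs of polynomial size for Gibbs states\\ under weak spatial mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear programs that bound local expectation values of a spin system on the $d$-dimensional grid from above and below. Fawzi and Fawzi proved that the spin-flip hierarchy reaches accuracy $\eps$ at size $\exp(O(\log^d(1/\eps)))$ under weak spatial mixing. They also proved that the weaker Markov chain hierarchy does so at size $\exp(O(\log^d(n/\eps)))$ if the chain on $n$ sites mixes rapidly. We impose the constraints of the weaker hierarchy on small connected sets instead of a ball, and show that size $\mathrm{poly}(1/\eps)$ is then enough. This holds in every dimension, uniformly in $n$, and under weak spatial mixing alone. The main step is a local factorization inequality for the entropy, which we derive from weak spatial mixing at a single temperature, without monotonicity or strong spatial mixing. The proof also shows that weak spatial mixing implies $O(n\log n)$ mixing of the Glauber dynamics on finite subgraphs of the grid, and exponential ergodicity on infinite ones.
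\end{abstract}

\section{Introduction}

Let
\[
\mu(x)=\frac{e^{-H(x)}}{Z}
\]
be a Gibbs distribution and let $f$ be an observable that depends on a few variables. A \emph{certified} algorithm for the expectation value $\mu(f)$ returns an interval that contains $\mu(f)$ whatever $H$ is. Assumptions on $H$ are needed only to predict how much work will make the interval short.

Linear programming gives such algorithms. One writes down linear identities satisfied by some marginals of $\mu$, and then minimizes and maximizes the expectation of $f$ subject to them. This paper asks how large the program must be for the two values to be within $\eps$ of each other.

\paragraph{Spin models} Let $G=(V,E)$ be a finite or infinite subgraph of the nearest-neighbor grid $\ZZ^d$, and let $\Sigma$ be a finite set of spins. We consider
\[
H(x)=\sum_{e=\{i,j\}\in E}h_e(x_i,x_j),\qquad \|h_e\|_\infty\le J,\qquad x\in\Sigma^V,
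\]
where the inverse temperature is absorbed in the $h_e$. The interactions need not be translation invariant or ferromagnetic. If $V$ is finite we write $n=|V|$. If $V$ is infinite, $\mu$ is a solution of the Dobrushin--Lanford--Ruelle (DLR) equations.

\paragraph{Contributions} Fawzi and Fawzi \cite{FF} analyzed two hierarchies indexed by a region $\Lambda$ containing the support $B$ of $f$. The DLR hierarchy imposes the spin-flip equations in $\Lambda$. Under weak spatial mixing it converges exponentially in $\dist(B,\Lambda^c)$ \cite[Theorem 2.4]{FF}. The Markov chain (MC) hierarchy imposes only stationarity under a Glauber dynamics $P$. It converges exponentially, with a prefactor $n$, provided that
\begin{equation}\label{eq:fast}
\sup_\nu\|\nu P^s-\mu\|_1\le c_1n(1-c_2/n)^s\qquad\text{for all }s\ge0
\end{equation}
\cite[Theorem 3.3]{FF}. In both cases $\Lambda$ is a ball of logarithmic radius, so the programs have quasi-polynomial size when $d\ge2$. We prove the following, assuming only weak spatial mixing.

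\begin{enumerate}
\item Impose the MC constraints on all sets of at most $k$ sites that are connected to $B$. This linear program has size $e^{O(k)}$, and its optimal values satisfy
\[
\LP^{\max}_{k,\MC}(f)-\LP^{\min}_{k,\MC}(f)\le\|f\|_\infty\,e^{C|B|-\gamma k}
\]
for constants $C,\gamma>0$ (Theorem~\ref{thm:main}). Accuracy $\eps$ is therefore certified by a program of size $\mathrm{poly}(1/\eps)$, independent of $n$. For $d\geq 2$, no choice of $\Lambda$ achieves this in the hierarchies of \cite{FF} (Remark~\ref{rem:lower}).

\item The original MC hierarchy converges exponentially without hypothesis \eqref{eq:fast} and without the prefactor $n$, also in infinite volume (Corollary~\ref{cor:region}).

\item Hypothesis \eqref{eq:fast} is itself a consequence of weak spatial mixing (Corollary~\ref{cor:mixing}). In infinite volume, the Glauber dynamics converges to $\mu$ exponentially fast from every initial state (Corollary~\ref{cor:ergodic}).
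\end{enumerate}

Our hypothesis is also satisfied if \eqref{eq:fast} holds uniformly over cubes (Remark~\ref{rem:cubes}). We do not treat general bounded-degree graphs or general non-reversible chains, which \cite[Theorem 3.3]{FF} allows. The degree of our polynomial depends on the model, and the value given by the proof is large.

The difficulty is that weak spatial mixing is not preserved by conditioning. Fixing the spins in a region creates a surface, and for $d\ge3$ correlations may travel along it. We avoid any estimate along such a surface by comparing $\mu$ with an auxiliary system in which some spins are duplicated (Lemma~\ref{lem:duplicate}).

\paragraph{Related work} The two hierarchies come from the bootstrap literature \cite{CGLRSY,CS}. Deterministic polynomial-time algorithms are known from strong spatial mixing on trees \cite{Weitz}, from zero-free regions \cite{PR}, and from coupling independence \cite{CFGZZ}. The last of these also uses linear programs, following Moitra \cite{Moitra}, and enumerating connected sets of logarithmic size is a standard device \cite{PR}. These results assume control of all pinnings, or of a complex neighborhood of a path of interactions. Under weak spatial mixing alone, the best general method we know is a transfer matrix computation in a box, which takes time $\exp(O(\log^{d-1}(1/\eps)))$. A recent algorithm for rapidly mixing open quantum systems \cite{SMBB} has the same dependence on $\eps$ as \cite{FF}.

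Rapid mixing uniformly in the boundary condition is equivalent to strong spatial mixing \cite{SZ,DSVW}, and strong spatial mixing yields entropy factorization \cite{Cesi,CP}. Weak spatial mixing was known to imply exponential ergodicity for attractive systems \cite{MO} and in dimension two \cite{MOS}. The closest recent result is due to Yin and Khemani \cite{YK}. They obtain a constant spectral gap on the torus when a point-to-set decay of correlations holds along a whole path of Gibbs states starting from a product state. Their decay condition is formally weaker than weak spatial mixing. Our argument needs no path, and it controls the entropy and the worst-case mixing time. Marcovici and Taati \cite{MT} prove exponential ergodicity by local entropy estimates when the stationary measure is a product measure. Sources for individual steps of the proof are given where they are used.

\paragraph{Notations} For $\Lambda\subseteq V$, let $\partial\Lambda$ be the set of sites outside $\Lambda$ with a neighbor in $\Lambda$, and let $\bar\Lambda=\Lambda\cup\partial\Lambda$. Adjacency, connectedness and $\dist$ refer to $G$. The words ``distance'' and ``diameter'' refer to the $\ell^\infty$ metric of $\ZZ^d$, which is at most $\dist$. We write $\Lambda^{+r}$ for the set of sites of $V$ within distance $r$ of $\Lambda$, and $x[\Lambda]$ for the restriction of $x$ to $\Lambda$.

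For finite $\Lambda$, $\mu^\eta_\Lambda$ is the Gibbs distribution in $\Lambda$ with boundary condition $\eta\in\Sigma^{\partial\Lambda}$. The Markov kernel $\sE_\Lambda$ resamples the spins in $\Lambda$ from this distribution, and $\sE_i=\sE_{\{i\}}$. Kernels act on functions from the left and on measures from the right. We have
\begin{equation}\label{eq:p0}
\mu_\Lambda^\eta(x)\ge p_0^{|\Lambda|},\qquad p_0=|\Sigma|^{-1}e^{-4dJ}.
\end{equation}

The cubes of a regular tiling of $\ZZ^d$ with side $\ell$ fall into $2^d$ \emph{parity classes} according to their index modulo $2$. Distinct cubes of one class are at distance at least $\ell+1$.

The letters $C,c$ denote positive constants that may change from line to line. All constants depend only on $d,|\Sigma|,J$ and on the parameters $\alpha,C_1,C_2$ of Definitions~\ref{def:glauber} and~\ref{def:wsm}.

\section{Linear programming relaxation via connected sets}\label{sec:lp}

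\begin{definition}\label{def:glauber}
A \emph{Glauber dynamics} is a family of Markov kernels $(P_i)_{i\in V}$ such that, for some $\alpha>0$:
\begin{enumerate}
\item $P_i$ changes only the spin at $i$, and reads only the spins at $i$ and its neighbors;
\item $\sE_iP_i=\sE_i$;
\item $P_i(x,y)\ge\alpha$ whenever $x$ and $y$ agree outside $i$.
\end{enumerate}
Its generator is $\cL=\sum_i(P_i-I)$. For finite $V$, the discrete-time chain is $P=\frac1n\sum_iP_i=I+\cL/n$.
\end{definition}

The heat-bath dynamics $P_i=\sE_i$ is an example. So is every reversible local chain of \cite{FF} whose flip probabilities are bounded below, once $P_i$ is replaced by $(I+P_i)/2$. This replacement does not change the programs below. We will use that $P_i\sE_\Lambda=\sE_\Lambda P_i=\sE_\Lambda$ for $i\in\Lambda$, and that $P_i$ commutes with $\sE_\Lambda$ for $i\notin\bar\Lambda$.

For a finite set $U$, the polytopes of \cite{FF} consist of probability distributions $\nu$ on $\Sigma^{\bar U}$:
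\[
\LP_{U,\DLR}=\{\nu:\nu\sE_i=\nu\ \ \forall i\in U\},\qquad
\LP_{U,\MC}=\{\nu:\nu(\cL g)=0\ \ \forall g\text{ supported on }U\}.
\]
The first is contained in the second, and both contain the marginal of $\mu$.

Fix a finite nonempty set $B$ and an integer $k\ge|B|$. Let $\cF_k$ be the family of sets $U\supseteq B$ such that $|U|\le k$ and every connected component of $U$ meets $B$. Define
\begin{equation}\label{eq:lp}
\LP_{k,\MC}=\left\{(\nu_U)_{U\in\cF_k}:\
\begin{array}{ll}
\nu_U\in\LP_{U,\MC}\text{ for all }U&\text{(Stationarity)}\\
\nu_U\text{ is a marginal of }\nu_{U'}\text{ if }U\subseteq U'&\text{(Consistency)}
\end{array}\right\}.
\end{equation}
For $f$ supported on $B$, let $\LP^{\min}_{k,\MC}(f)$ and $\LP^{\max}_{k,\MC}(f)$ be the minimum and maximum of $\nu_B(f)$ over \eqref{eq:lp}. The marginals of $\mu$ are feasible, so for every spin system
\[
\LP^{\min}_{k,\MC}(f)\le\mu(f)\le\LP^{\max}_{k,\MC}(f).
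\]
Using $\LP_{U,\DLR}$ in \eqref{eq:lp} gives an interval that is at least as tight.

A set $U\in\cF_k$ is determined by a breadth-first search from $B$ that records, at each visited site, which of its at most $2d$ neighbors lie in $U$. Hence $|\cF_k|\le4^{dk}$. Since $|\bar U|\le(2d+1)k$, the program has $e^{O(k)}$ variables and constraints.

\paragraph{Convergence} We use the following form of weak spatial mixing. It allows any polynomial prefactor, so it is implied by \cite[Definition 2.3]{FF}.

\begin{definition}\label{def:wsm}
The system has \emph{weak spatial mixing} if there are $C_1,C_2>0$ such that, for all finite $B\subseteq\Lambda\subseteq V$, all $f$ supported on $B$ and all $\eta,\tau\in\Sigma^{\partial\Lambda}$,
\[
|\mu^\eta_\Lambda(f)-\mu^\tau_\Lambda(f)|\le\|f\|_\infty\,(2|\Lambda|)^{C_1}e^{-C_2\dist(B,\Lambda^c)}.
\]
\end{definition}

\begin{theorem}\label{thm:main}
Assume weak spatial mixing, and fix a Glauber dynamics. There are constants $C,\gamma>0$ such that for every $f$ supported on a finite nonempty set $B$ and every $k\ge|B|$,
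\[
\LP^{\max}_{k,\MC}(f)-\LP^{\min}_{k,\MC}(f)\le\|f\|_\infty\,e^{C|B|-\gamma k}.
\]
In particular, if $\|f\|_\infty\le1$ and $0<\eps<1$, a linear program of size $e^{O(|B|)}\eps^{-O(1)}$ certifies $\mu(f)$ to within $\eps$.
\end{theorem}

The proof occupies Sections~\ref{sec:entropy} and~\ref{sec:chain}. We first record what the theorem says about the hierarchy indexed by regions.

\begin{corollary}\label{cor:region}
Under the same assumptions, for every finite $\Lambda\supseteq B$ and all $\nu,\nu'\in\LP_{\Lambda,\MC}$,
\[
|\nu(f)-\nu'(f)|\le\|f\|_\infty\,e^{C|B|-\gamma\,\dist(B,\Lambda^c)}.
\]
\end{corollary}
\begin{proof}
Let $r$ be an integer with $1\le r\le\dist(B,\Lambda^c)$, and let $k=|B|+r-1\geq r$. Every $U\in\cF_k$ lies in $\Lambda$, so the marginals of $\nu$ and of $\nu'$ are feasible for \eqref{eq:lp}.
\end{proof}

\begin{remark}[Lower bounds]\label{rem:lower}
Consider the ferromagnetic Ising model on $\ZZ^d$ at any inverse temperature $\beta>0$, with $f(x)=x_0$. The Gibbs distributions with all-plus and all-minus boundary conditions belong to $\LP_{\Lambda,\DLR}$. Deleting all edges except those of a shortest path from $0$ to $\Lambda^c$, Griffiths' inequality gives
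\[
\mu^+_\Lambda(f)-\mu^-_\Lambda(f)\ge2(\tanh\beta)^{\dist(0,\Lambda^c)}.
\]
So in either hierarchy of \cite{FF}, accuracy $\eps$ forces $\Lambda$ to contain a ball of radius $\Omega(\log(1/\eps))$, and the program has $\exp(\Omega(\log^d(1/\eps)))$ variables. Taking for $\Lambda$ the ball of radius $k-1$ shows that the gap of \eqref{eq:lp} is at least $2(\tanh\beta)^k$. Thus exponential decay in $k$ is best possible in Theorem~\ref{thm:main}.
\end{remark}

\begin{remark}[Rapid mixing as the hypothesis]\label{rem:cubes}
Let $G$ be $\ZZ^d$ or a cube, and let $|\Sigma|=2$. Suppose that the heat-bath dynamics satisfies \eqref{eq:fast} on every finite subcube with free boundary, with the same $c_1,c_2$. Then Definition~\ref{def:wsm} holds. Indeed, if $\Lambda$ is connected then $\bar\Lambda$ lies in a subcube with $n'\le(|\Lambda|+2)^d$ sites. In that subcube, the proof of \cite[Theorem 3.3]{FF} bounds the gap over $\LP_{\Lambda,\MC}$ by $O(|B|n')\|f\|_\infty e^{-\Omega(\dist(B,\Lambda^c))}$, and every $\mu_\Lambda^\eta\otimes\delta_\eta$ is feasible. For general $\Lambda$, the measure $\mu_\Lambda^\eta$ is a product over the components of $\Lambda$, and the total variation bounds add up.
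\end{remark}

\section{Entropy factorization via duplicated spins}\label{sec:entropy}

From now on we assume weak spatial mixing. Each statement in this section, as well as Lemmas~\ref{lem:sweep} and~\ref{lem:forget}, involves finitely many sites. If $V$ is infinite, we replace $\mu$ by its marginal on a finite set containing these sites and their neighbors. All probability spaces in these statements are therefore finite.

For a random variable $\Phi\ge0$ and a random variable $Y$, put
\[
\Ent(\Phi\mid Y)=\EE\Big[\Phi\log\frac{\Phi}{\EE[\Phi\mid Y]}\Big]
=\inf_{g>0}\EE\Big[\Phi\log\frac{\Phi}{g(Y)}-\Phi+g(Y)\Big],
\]
and write $\Ent(\Phi)$ when $Y$ is constant. The last integrand is nonnegative. We use three standard facts.
\begin{itemize}
\item[(E1)] Monotonicity: $\Ent(\Phi\mid Y,Y')\le\Ent(\Phi\mid Y)$.
\item[(E2)] Holley--Stroock comparison: if $\PP\le R\,\PP'$, then $\Ent_\PP(\Phi\mid Y)\le R\,\Ent_{\PP'}(\Phi\mid Y)$.
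\item[(E3)] Tensorization: if $Y_1,\dots,Y_s$ are independent, then $\Ent(\Phi)\le\sum_a\Ent(\Phi\mid(Y_b)_{b\ne a})$.
\end{itemize}
In (E3), $\Phi$ need not be a function of the $Y_a$: apply the usual inequality to $\EE[\Phi\mid Y_1,\dots,Y_s]$ and use the chain rule.

For a local function $\phi\ge0$ and $X\sim\mu$, let $\Ent_A\phi=\Ent(\phi(X)\mid X[A^c])$. By (E1) this is increasing in $A$. By (E3) and the Markov property, it is at most the sum of $\Ent_{A'}\phi$ over the components $A'$ of $A$. Comparing $\mu^\eta_K$ with the uniform distribution by (E2) and (E3) gives the crude bound
\begin{equation}\label{eq:crude}
\Ent_K\phi\le e^{8dJ|K|}\sum_{i\in K}\Ent_i\phi.
\end{equation}
The main result of this section replaces the exponential factor by a constant, at the price of slightly enlarging $K$ on the right.

\begin{theorem}\label{thm:factor}
There is a constant $\kappa$ such that for all $N\ge2$, all $K\subseteq V$ with $|K|\le N$, and all local $\phi\ge0$,
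\[
\Ent_K\phi\le\kappa\sum_{i\in K^{+r(N)}}\Ent_i\phi,\qquad r(N)=2\lceil\log^3N\rceil.
\]
\end{theorem}

The enlargement matters: without it, the inequality would imply strong spatial mixing \cite{SZ}.

We start with a multiplicative form of weak spatial mixing. This implication is due to Alexander \cite{Alexander}; we give a proof for our setting.

\begin{lemma}\label{lem:ratio}
There is a constant $C_3$ with the following property. Let $N\ge2$, $|W|\le N$ and $w\ge C_3\log N$, and let $\Lambda\supseteq W^{+w}$ be finite. Then every $g\ge0$ supported on $W$ satisfies
\[
(1+1/N)^{-1}\mu(g)\le\sE_\Lambda g\le(1+1/N)\,\mu(g).
\]
\end{lemma}
\begin{proof}
Since $\sE_\Lambda=\sE_\Lambda\sE_{\Lambda'}$ for $\Lambda'\subseteq\Lambda$, it is enough to treat $\Lambda=W^{+2u}$ with $u=\lceil C\log N\rceil$. Let $S=W^{+u}\setminus W^{+(u-1)}$. Under $\mu_\Lambda^\eta$, let $p_\eta(\xi)$ be the law of the spins $\xi$ on $W$, and let $q_{\xi\eta}(s)$ be the conditional law of the spins $s$ on $S$ given $\xi$. By Definition~\ref{def:wsm} for $S\subseteq\Lambda\setminus W$, any two of the laws $q_{\xi\eta}$ are within total variation distance
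\[
\delta=(2N(4u+1)^d)^{C_1}e^{-C_2u}.
\]
Choose $C$ so that $\delta<1$ and $(1-\delta)^{-2}\le1+1/N$.

The set $S$ separates $W$ from $\Lambda^c$. So $p_\eta(\xi)q_{\xi\eta}(s)$ is a function of $(\xi,s)$ times a function of $(s,\eta)$, and therefore
\[
p_\eta(\xi)p_{\eta'}(\xi')\,q_{\xi\eta}(s)q_{\xi'\eta'}(s)
=p_{\eta'}(\xi)p_{\eta}(\xi')\,q_{\xi\eta'}(s)q_{\xi'\eta}(s).
\]
Take square roots and sum over $s$. Both sums of the form $\sum_s\sqrt{q(s)q'(s)}$ lie in $[1-\delta,1]$, so
\[
p_\eta(\xi)p_{\eta'}(\xi')\le(1+1/N)\,p_{\eta'}(\xi)p_\eta(\xi').
\]
Summing over $\xi'$ gives $p_\eta\le(1+1/N)p_{\eta'}$ for all $\eta,\eta'$. The marginal of $\mu$ on $W$ is an average of the $p_\eta$, which proves the lemma.
\end{proof}

\paragraph{Erasing a region} Call a random configuration \emph{$R$-balanced} if the density of its law with respect to $\mu$ takes values in $[1/R,R]$.

\begin{definition}
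A sequence of random configurations $X_0,\dots,X_m$ \emph{erases} $K$ if the conditional law of $X_m$ given $X_0$ does not depend on $X_0[K]$. It has \emph{moves} $M_1,\dots,M_m\subseteq V$ if these sets are deterministic and $X_{j-1},X_j$ always agree outside $M_j$. The sequence need not be a Markov chain.
\end{definition}

The next lemma erases the interior of $A\cup B$ with one move near $A$ and one move near $B$. It uses two copies of the spins in $A$. One copy interacts only with $B$, and the other only with the exterior. This adapts the ``cut inflation'' of causal inference \cite{WSF} to Gibbs distributions.

\begin{lemma}\label{lem:duplicate}
Let $A,B$ be disjoint finite sets, let $w\ge C_3\log\max(2,|A^{+1}|)$ be an integer, and let $K^{+(w+2)}\subseteq A\cup B$. There is a sequence $X,Z,Y$ of $2$-balanced configurations that erases $K$ and has moves $A^{+(w+1)}$ and $B^{+(w+1)}$.
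\end{lemma}
\begin{proof}
Let $O=(A\cup B)^c$ and write configurations as $(o,b,a)$. Let $H_A$, $H_{AB}$ and $H_{AO}$ be the sums of $h_e$ over the edges inside $A$, between $A$ and $B$, and between $A$ and $O$. Draw $(o,b,a_1,a_2)$ with probability proportional to
\begin{align}
&\mu(o,b,a_1)\exp\big(H_{AO}(a_1,o)-H_{AO}(a_2,o)-H_A(a_2)\big)\label{eq:chart1}\\
={}&\mu(o,b,a_2)\exp\big(H_{AB}(a_2,b)-H_{AB}(a_1,b)-H_A(a_1)\big).\label{eq:chart2}
\end{align}
The two expressions are equal by the DLR equations in $A$. Put $\tilde X=(o,b,a_1)$ and $\tilde Z=(o,b,a_2)$.

Let $W_1$ be the set of endpoints of edges between $A$ and $O$, and $W_2$ the set of endpoints of edges between $A$ and $B$. Then $W_1\subseteq A^{+1}\cap O^{+1}$ and $W_2\subseteq A^{+1}\cap B^{+1}$. Summing \eqref{eq:chart1} over $a_2$ shows that $\tilde X$ has a density $g_1$ with respect to $\mu$ that is supported on $W_1$. Summing \eqref{eq:chart2} over $a_1$ shows that $\tilde Z$ has a density $g_2$ supported on $W_2$.

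Using fresh randomness each time, draw
\[
X\sim\sE_{W_1^{+w}}(\tilde X,\cdot),\qquad
Z\sim\sE_{W_2^{+w}}(\tilde Z,\cdot),\qquad
Y\sim\sE_{B^{+(w+1)}}(Z,\cdot).
\]
The densities of $X$ and $Z$ are $\sE_{W_1^{+w}}g_1$ and $\sE_{W_2^{+w}}g_2$. By Lemma~\ref{lem:ratio}, $X$ and $Z$ are $2$-balanced, and hence so is $Y$. The moves are as claimed by construction.

It remains to check that $K$ is erased. Since $B\cup W_2^{+w}\subseteq B^{+(w+1)}$, the conditional law of $Y$ given $(\tilde X,a_2,X)$ depends only on $(o,a_2)$. The set $W_1^{+w}$ and its boundary lie in $O^{+(w+2)}$, which is disjoint from $K$. So $X$ agrees with $\tilde X$ on $\bar K$, and the resampling that produces $X$ does not read the spins in $K$. The exponential in \eqref{eq:chart1} does not involve $\tilde X[K]$ either. Thus the joint probability of $(\tilde X,a_2,X,Y)$ depends on $X[K]=\tilde X[K]$ only through the factor $\mu_K^{X[\partial K]}(X[K])$ of $\mu(\tilde X)$. Hence $X[K]$ and $Y$ are conditionally independent given $X[K^c]$.
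\end{proof}

Call a set \emph{$\ell$-scattered} if all its connected components have diameter at most $\ell$. Iterating Lemma~\ref{lem:duplicate} erases any finite set with a bounded number of scattered moves.

\begin{lemma}\label{lem:erase}
There are $m,R$ depending only on $d$ such that the following holds. If $N\ge2$ and $|K|\le N$, then for some positive integer $\rho\le C\log N$, the set $K$ is erased by a sequence $X_0,\dots,X_m$ of $R$-balanced configurations whose moves are $4\rho$-scattered subsets of $K^{+\rho}$.
\end{lemma}
\begin{proof}
Let $w$ be a positive integer and $v=2w+3$. Define $R_1=1$ and $R_p=2R_{p-1}^2$. We prove the following claim by induction on $p$.

\emph{If $K=K_1\cup\dots\cup K_p$ and $w\ge C_3\log\max(2,|K^{+pv}|)$, then $K$ is erased by an $R_p$-balanced sequence with $2^p-1$ moves, each contained in one of the sets $K_a^{+(p-1)v}$.}

For $p=1$, take $X_0\sim\mu$ and resample $K$. For $p>1$, apply Lemma~\ref{lem:duplicate} with $B=K_p^{+(w+2)}$ and $A=K^{+(w+2)}\setminus B$. We obtain a sequence $X,Z,Y$ that erases $K$, where $Z$ and $Y$ agree outside $K_p^{+v}$, and $X$ and $Z$ agree outside
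\[
K'=K_1^{+v}\cup\dots\cup K_{p-1}^{+v}.
\]
By induction, some $R_{p-1}$-balanced sequence $U_0,\dots,U_s$ with $s=2^{p-1}-1$ erases $K'$, and each of its moves lies in a set $K_a^{+(p-1)v}$.

The conditional laws of $U_s$ given $U_0=X$ and given $U_0=Z$ coincide. Given $(X,Z,Y)$, draw $X^*$ from this common law. Then draw a path from $X$ to $X^*$ and a path from $Z$ to $X^*$, each from the law of $(U_j)$ conditioned on its endpoints. The law of either path is that of $(U_j)$, reweighted by a function of $U_0$ with values in $[1/(2R_{p-1}),2R_{p-1}]$. So all their members are $R_p$-balanced. The sequence $X,\dots,X^*,\dots,Z,Y$ proves the claim.

Now take $p=2^d$, $w=\lceil C\log N\rceil$ and $\rho=pv$. Since $|K^{+\rho}|\le N(2\rho+1)^d$, the condition on $w$ holds if $C$ is large. Tile $\ZZ^d$ with cubes of side $2\rho+1$, and let $K_a$ be the part of $K$ in the $a$-th parity class. The $\rho$-neighborhoods of distinct cubes of one class are at distance at least $2$, so $K_a^{+\rho}$ is $4\rho$-scattered.
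\end{proof}

\paragraph{From erasure to entropy} For variances, one could now apply the triangle inequality along the sequence. Entropy has no triangle inequality. Instead we show that one move increases the entropy carried by scattered sets by at most a constant factor, provided the scale is allowed to change by a constant factor too.

\begin{lemma}\label{lem:scattered}
There is a constant $C_4\ge1$ such that, for $N\ge2$, $|K|\le N$ and local $\phi\ge0$, some $(C_4\log N)$-scattered set $A\subseteq K^{+C_4\log N}$ satisfies $\Ent_K\phi\le C_4\,\Ent_A\phi$.
\end{lemma}
\begin{proof}
Take the sequence of Lemma~\ref{lem:erase}, with moves $M_1,\dots,M_m$. Put $\Phi=\phi(X_0)$ and
\[
e_j(A)=\Ent(\Phi\mid X_j[A^c]),\qquad
I_j(\ell)=\max\{e_j(A):A\subseteq K^{+\rho}\text{ is $\ell$-scattered}\}.
\]
We claim that for every integer $\ell\ge4\rho$ and $1\le j\le m$,
\begin{equation}\label{eq:onestep}
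I_j(\ell)\le2^dR^2\,I_{j-1}(13\ell).
\end{equation}

Let $A\subseteq K^{+\rho}$ be $\ell$-scattered. Tile $\ZZ^d$ with cubes of side $7\ell$, and assign each component of $A$ to a cube that it meets. Let $A_a$ be the union of the components assigned to the $a$-th parity class. Under $\mu$, the spins on $A_1,\dots,A_{2^d}$ are independent given those on $A^c$. Reweight the probability space by a function of $X_j$ so that $X_j$ has law $\mu$, apply (E3) conditionally on $X_j[A^c]$, and undo the reweighting. By (E2) this costs a factor $R^2$, so
\[
e_j(A)\le R^2\sum_ae_j(A_a)\le R^2\sum_ae_j(A_a\cup M_j)=R^2\sum_ae_{j-1}(A_a\cup M_j).
\]
The second step is (E1). The last holds because $X_j$ and $X_{j-1}$ agree outside $M_j$.

A component of $M_j$ that neither meets nor neighbors $A_a$ is a whole component of $A_a\cup M_j$. All other sites of $A_a\cup M_j$ are within distance $2\ell+1\le3\ell$ of a cube of class $a$. The $3\ell$-neighborhoods of these cubes have diameter less than $13\ell$ and are at distance at least $2$ from each other. So $A_a\cup M_j$ is $13\ell$-scattered, which proves \eqref{eq:onestep}.

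Because the sequence erases $K$, we have $\EE[\Phi\mid X_0[K^c],X_m]=\EE[\Phi\mid X_0[K^c]]$. By (E2), (E1) and \eqref{eq:onestep},
\[
\Ent_K\phi\le R\,\Ent(\Phi\mid X_0[K^c],X_m)\le R\,e_m(\emptyset)\le R\,(2^dR^2)^m\,I_0(13^m\cdot4\rho).
\]
Finally, $e_0(A)\le R\,\Ent_A\phi$ by (E2), and $m$ and $R$ are constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
We first prove the inequality with a logarithmic loss, and then remove the loss.

\emph{Step 1.} We show by induction on $N$ that, for a constant $C_5$,
\begin{equation}\label{eq:logloss}
\Ent_K\phi\le C_5\log N\sum_{i\in K^{+2C_4\log N}}\Ent_i\phi\qquad\text{whenever }|K|\le N.
\end{equation}
The components of the set $A$ in Lemma~\ref{lem:scattered} have at most $N'=\lceil(C_4\log N+1)^d\rceil$ sites. Choose $N_0$, independently of $C_5$, so that for $N\ge N_0$,
\[
N'\le\sqrt N\qquad\text{and}\qquad C_4\log N'\,(4C_4\log N'+1)^d\le\log N.
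\]
By \eqref{eq:crude}, we can choose $C_5$ so that \eqref{eq:logloss} holds for $N<N_0$. For $N\ge N_0$, apply the induction hypothesis to each component of $A$. The enlarged components lie in $K^{+2C_4\log N}$, and each site belongs to at most $(4C_4\log N'+1)^d$ of them. This gives \eqref{eq:logloss}.

\emph{Step 2.} Let $\kappa(N)$ be the smallest number, at least $1$, for which the theorem holds at the given $N$. It is finite by \eqref{eq:crude}. Let $N$ be large, $|K|\le N$, $\ell=\lceil\log^3N\rceil$ and $w=\lceil2C_3\log N\rceil$. Choose $s\in\{1,\dots,\ell\}^d$ uniformly at random. Call $i\in\ZZ^d$ a wall site if $i_a\equiv s_a\pmod\ell$ for some coordinate $a$. The remaining sites form mutually nonadjacent cubes of side $\ell-1$. Let $U$ be the set of sites of $V$ in those cubes that meet $K$, and put
\[
\Lambda=U\cup K,\qquad U^\circ=\{i\in U:\{i\}^{+w}\subseteq U\},\qquad\Gamma=\Lambda\setminus U^\circ.
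\]
Then $\Lambda\subseteq K^{+\ell}$, $|\Lambda|\le N^2$, and every site of $\Gamma$ is within distance $w$ of a wall.

Condition on the spins outside $\Lambda$. By Lemma~\ref{lem:ratio}, the law of the spins on $U^\circ$ given those on $\Lambda\setminus U$ is within a factor $1+1/N$ of a fixed law. So a reweighting by at most this factor makes the two groups of spins independent. By (E2) and (E3),
\[
\Ent_K\phi\le\Ent_\Lambda\phi\le(1+1/N)^2\big(\Ent_U\phi+\Ent_\Gamma\phi\big).
\]
Bound $\Ent_U\phi$ cube by cube, using $\kappa(N'')$ with $N''=\ell^d$. Bound $\Ent_\Gamma\phi$ by \eqref{eq:logloss} with $N^2$ in place of $N$. Only sites of $K^{+2\ell}=K^{+r(N)}$ appear in these bounds.

Now average over $s$. The expected number of cubes within distance $r(N'')$ of a given site is at most $(1+2r(N'')/\ell)^d$. A given site appears in the bound for $\Gamma$ with probability at most $C\log N/\ell$. Since $r(N'')=O((\log\log N)^3)$, we obtain
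\[
\kappa(N)\le\Big(1+\frac1N\Big)^2\Big[\Big(1+\frac{2r(N'')}{\ell}\Big)^d\kappa(N'')+\frac{C\log^2N}{\ell}\Big]
\le\Big(1+\frac{C}{\log N}\Big)\kappa(N'').
\]
For large $N$ we have $N''\le\sqrt N$. So along the iteration $N\mapsto N''$ the terms $1/\log N$ grow at least geometrically, and their sum is bounded. Hence $\sup_N\kappa(N)$ is bounded by a constant.
\end{proof}

\section{Convergence via the Markov chain}\label{sec:chain}

For a probability distribution $\nu=\phi\mu$, let
\[
D_\Lambda(\nu)=D(\nu\,\|\,\nu\sE_\Lambda)=\Ent_\Lambda\phi,
\]
where $D$ is the relative entropy. By \eqref{eq:p0}, $D_\Lambda(\nu)\le|\Lambda|\log(1/p_0)$. An update at a site $i\in\Lambda$ satisfies
\begin{equation}\label{eq:drop}
D_\Lambda(\nu P_i)\le D_\Lambda(\nu)-\alpha D_i(\nu).
\end{equation}
To see this, write $P_i=\alpha\sE_i+(1-\alpha)P_i'$, where $P_i'$ is a Markov kernel with $P_i'\sE_\Lambda=\sE_\Lambda P'_i=\sE_\Lambda$. The chain rule gives $D_\Lambda(\nu\sE_i)=D_\Lambda(\nu)-D_i(\nu)$, and data processing gives $D_\Lambda(\nu P_i')\le D_\Lambda(\nu)$. Convexity then yields \eqref{eq:drop}.

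\begin{corollary}\label{cor:mixing}
If $V$ is finite and weak spatial mixing holds, then $\|\nu P^s-\mu\|_1\le C\sqrt n\,(1-c/n)^s$ for all $\nu$ and $s$. In particular \eqref{eq:fast} holds.
\end{corollary}
\begin{proof}
Convexity, \eqref{eq:drop} and Theorem~\ref{thm:factor} with $K=V$ give $D(\nu P\|\mu)\le(1-\frac{\alpha}{\kappa n})D(\nu\|\mu)$. Iterate and apply Pinsker's inequality.
\end{proof}

\paragraph{Local forgetting} Theorem~\ref{thm:main} needs a local version of this corollary, valid for a fixed order of updates. For a word $\bw=(j_1,\dots,j_m)$ of sites, let $P_\bw=P_{j_1}\cdots P_{j_m}$. A \emph{chain} in $\bw$ is a subsequence in which consecutive letters are equal or adjacent. The \emph{depth} of $\bw$ is the largest number of letters in a chain. If $\bw$ has depth at most $h$ and $g$ is supported on $S$, then $P_\bw g$ is supported on $S^{+h}$.

The \emph{past} of a set $A$ is the subword $\bw'$ formed by the letters that start a chain ending in $A$. Let $\bw''$ be the complementary subword. If a letter of $\bw''$ precedes a letter of $\bw'$, the two are distinct and nonadjacent, so their kernels commute. Hence
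\begin{equation}\label{eq:past}
P_\bw=P_{\bw'}P_{\bw''}.
\end{equation}

The next lemma is a local form of the peeling argument behind the detectability lemma \cite{AAV}. A global entropy version, for systematic scans, is given in \cite{BR}.

\begin{lemma}\label{lem:sweep}
Let $N\geq2$, $|K|\le N$ and $r\ge r(N)$. Suppose that $\bw$ has depth at most $h$ and contains every site of $K^{+r}$. Then for every $\nu$,
\[
D_K(\nu P_\bw)\le(1+c/h)^{-1}D_{K^{+(r+h)}}(\nu).
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:past} with $A=K^{+r}\supseteq\bar K$. The kernel $P_{\bw''}$ commutes with $\sE_K$, so it does not increase $D_K$. We may thus assume $\bw=\bw'$. Then all letters lie in $\Lambda=K^{+(r+h)}$. Let $\nu_s=\nu P_{j_1}\cdots P_{j_s}$.

Let $\sd(\nu,\nu')=\|\sqrt\nu-\sqrt{\nu'}\|_2$ be the Hellinger distance, which Markov kernels do not increase. Put $\sd_i(\nu)=\sd(\nu,\nu\sE_i)$. Then
\[
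\sd_i(\nu)^2\le D_i(\nu)\le C\,\sd_i(\nu)^2.
\]
The first inequality is standard. The second holds because $\nu\le\nu\sE_i/p_0$ and $z\log z-z+1\le C(\sqrt z-1)^2$ on $[0,1/p_0]$.

If $j$ is not adjacent to $i$ (this includes $j=i$), then $P_j$ commutes with $\sE_i$, so $\sd_i(\nu P_j)\le\sd_i(\nu)$. For any $j$, the identity $\sE_jP_j=\sE_j$ gives $\sd(\nu,\nu P_j)\le2\sd_j(\nu)$, and hence $\sd_i(\nu P_j)\le\sd_i(\nu)+4\sd_j(\nu)$. Fix $i\in K^{+r}$ and follow $\sd_i$ from just before an occurrence of the letter $i$ to the end of the word. This gives
\[
\sd_i(\nu_m)\le4\sum_{s:\ j_s\in\overline{\{i\}}}\sd_{j_s}(\nu_{s-1}).
\]
Each site occurs at most $h$ times, so the sum has at most $(2d+1)h$ terms. Theorem~\ref{thm:factor}, the Cauchy--Schwarz inequality and \eqref{eq:drop} now give
\[
D_K(\nu_m)\le\kappa\sum_{i\in K^{+r}}D_i(\nu_m)\le Ch\sum_{s}D_{j_s}(\nu_{s-1})
\le\frac{Ch}{\alpha}\big(D_\Lambda(\nu)-D_\Lambda(\nu_m)\big).
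\]
Since $D_\Lambda(\nu_m)\ge D_K(\nu_m)$, the lemma follows.
\end{proof}

For a large integer $t$, which will be fixed at the end of the proof of Lemma~\ref{lem:round}, set
\[
h=8(2d+1)t,\qquad\rho=ht^2,\qquad L=t^{3d+4}.
\]
Let $\sR_Wg$ be the function obtained from $g$ by setting all spins in $W$ to a fixed value.

\begin{lemma}\label{lem:forget}
Let $t$ be large enough and $|W^{+3\rho}|\le L^d$. Let $\bw$ be a concatenation of $t^2$ words, each of depth at most $h$ and each containing every site of $W^{+3\rho}$. Then for every local function $g$,
\[
\|(I-\sR_W)P_\bw g\|_\infty\le e^{-ct}\|g\|_\infty.
\]
\end{lemma}
\begin{proof}
Let $K_j=W^{+(\rho+2hj)}$ for $0\le j\le t^2$, so that $K_{t^2}=W^{+3\rho}$. For large $t$ we have $r(L^d)\le h$. Apply Lemma~\ref{lem:sweep} with $r=h$ to each of the $t^2$ words, using $K_0$ for the last word, $K_1$ for the one before, and so on. For every configuration $x$ this gives
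\[
D_{K_0}(\delta_xP_\bw)\le(1+c/h)^{-t^2}L^d\log(1/p_0).
\]
By Pinsker's inequality, $\|P_\bw g-P_\bw\sE_{K_0}g\|_\infty\le\frac12e^{-ct}\|g\|_\infty$ for large $t$. The function $\sE_{K_0}g$ does not depend on the spins in $W^{+\rho}$, and $\bw$ has depth at most $\rho$. So $P_\bw\sE_{K_0}g$ does not depend on the spins in $W$, and $I-\sR_W$ annihilates it. Since $I-\sR_W$ has norm at most $2$, the lemma follows.
\end{proof}

The bound does not depend on the support of $g$. This will allow us to multiply it over disjoint regions.

\paragraph{Shrinking the support} Give every site an independent Poisson clock of rate one. For $g$ supported on a finite set $S$, define a process $(g_u,S_u)_{u\ge0}$ started at $(g,S)$ as follows. When the clock at a site $i$ of the current set rings, apply $P_i$ to the current function and add the neighbors of $i$ to the current set. Then $g_u$ is supported on $S_u$, $\|g_u\|_\infty\le\|g\|_\infty$ and $\mu(g_u)=\mu(g)$.

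The set $S_u$ only grows. However, after a constant time $g_u$ splits into pieces that typically have much smaller support than $g$. The argument is in the spirit of information percolation \cite{LS} and its coarse-grained form \cite{Ott}, with a signed decomposition in place of a coupling.

\begin{lemma}\label{lem:round}
There are constants $T,\theta,\gamma>0$ such that the following holds for every $g$ supported on a finite set $S$. Almost surely, there is a finite decomposition $g_T=\sum_\cA g^\cA$ in which $g^\cA$ is supported on a set $S^\cA\subseteq S_T$ and $\|g^\cA\|_\infty\le\lambda_\cA\|g\|_\infty$. The weights satisfy $\sum_\cA\lambda_\cA\ge1$ and
\begin{equation}\label{eq:round}
\EE\Big[e^{\gamma|S_T|}\sum_\cA\lambda_\cA\,e^{\theta|S^\cA|}\Big]\le e^{3\theta|S|/4}.
\end{equation}
\end{lemma}
\begin{proof}
Let $T=t^3$, and divide $[0,T]$ into $t^2$ epochs of length $t$. Tile $\ZZ^d$ with cubes of side $L$, called cells. The \emph{core} $Q^\circ$ of a cell $Q$ consists of the sites of $V\cap Q$ at distance more than $5\rho$ from $\ZZ^d\setminus Q$. Under a uniformly random shift of the tiling, a given site lies outside the cores with probability at most $10d\rho/L$. Since $\rho^{d+1}/L=O(1/t)$, for large $t$ we can fix a shift such that
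\begin{equation}\label{eq:shift}
\text{at most $|S|/4$ sites of $S^{+\rho}$ lie outside the cores.}
\end{equation}
Let $\cC$ be the set of cells within distance $\rho$ of $S$. Then $|\cC|\le2^d|S|$.

\emph{Bad cells.} A \emph{walk} is a sequence of rings at increasing times in which consecutive sites are equal or adjacent. Call a cell $Q$ \emph{bad} if there is an epoch in which some site of $V\cap Q$ does not ring, or which contains a walk of $h+1$ rings starting in $Q$. For large $t$, this has probability at most
\[
L^dt^2\Big(e^{-t}+\frac{((2d+1)t)^{h+1}}{(h+1)!}\Big)\le L^dt^2\big(e^{-t}+(e/8)^{h+1}\big)\le e^{-t/2}.
\]
The event depends only on clocks within distance $h$ of $Q$, so cells of one parity class are bad independently. Therefore any $m$ given cells are all bad with probability at most $p^m$, where $p=\exp(-t/2^{d+1})$.

Say that two cells touch if they are at distance $1$. Let $\cB$ be the union of those clusters of touching bad cells that contain a cell of $\cC$. At most $(e3^d)^m$ connected sets of $m$ cells contain a given cell. So for large $t$ the set $\cB$ is almost surely finite, and
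\begin{equation}\label{eq:animals}
\EE\,e^{2|\cB|}\le\Big(1+\sum_{m\ge1}(e^33^dp)^m\Big)^{|\cC|}\le e^{Cp|S|}.
\end{equation}

\emph{Growth of the support.} Let $\hat\cB$ be the set of sites in cells that belong to $\cB$ or touch a cell of $\cB$. We claim that
\begin{equation}\label{eq:growth}
S_T\subseteq S^{+\rho}\cup\hat\cB.
\end{equation}
Every site $j\in S_T\setminus S$ is adjacent to the end of a walk that starts in $S$. If the walk has at most $\rho$ rings, then $j\in S^{+\rho}$. Otherwise, any $\rho+1$ consecutive rings of the walk include $h+1$ in a single epoch, and so include a ring in a bad cell. Thus the first bad cell visited is in $\cC$. Successive visits to bad cells are at distance at most $\rho+1\le L$, so all bad cells visited are in $\cB$. Finally, $j$ is within distance $\rho+1$ of the last one. This proves \eqref{eq:growth}.

\emph{The decomposition.} None of the cells in $\cG=\cC\setminus\cB$ is bad. For $\cA\subseteq\cG$ put
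\[
g^\cA=\prod_{Q\in\cG\setminus\cA}\sR_{Q^\circ}\prod_{Q\in\cA}(I-\sR_{Q^\circ})\,g_T,
\qquad S^\cA=S_T\setminus\bigcup_{Q\in\cG\setminus\cA}Q^\circ.
\]
These functions sum to $g_T$, and $g^\cA$ is supported on $S^\cA$.

Let $\bw$ list, in order of decreasing time, all rings during $[0,T]$ at sites of $S_T$ and of the cells in $\cC$. A ring outside the current set acts trivially on the current function, so $g_T=P_\bw g$. Chains in $\bw$ are walks read backwards. For $Q\in\cG$, let $\bw_Q$ be the past of $(Q^\circ)^{+3\rho}$ in $\bw$. A walk starting in $(Q^\circ)^{+3\rho}$ has at most $\rho$ rings, because otherwise its first $\rho+1$ rings would lie in $Q$ and make $Q$ bad. So the letters of $\bw_Q$ lie in $(Q^\circ)^{+4\rho}$, and $P_{\bw_Q}$ reads and changes only spins in $Q$. Since $Q$ is not bad, $\bw_Q$ split into epochs satisfies the hypotheses of Lemma~\ref{lem:forget} with $W=Q^\circ$.

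Operators that act in different cells commute. Applying \eqref{eq:past} to $\bigcup_{Q\in\cA}(Q^\circ)^{+3\rho}$ therefore gives
\[
\prod_{Q\in\cA}(I-\sR_{Q^\circ})\,P_\bw=\prod_{Q\in\cA}\big[(I-\sR_{Q^\circ})P_{\bw_Q}\big]\,P_{\bw''}.
\]
By Lemma~\ref{lem:forget} we may take $\lambda_\cA=\delta^{|\cA|}$ with $\delta=e^{-ct}$. In particular $\lambda_\emptyset=1$.

\emph{The estimate.} Let $M=(3L)^d$. By \eqref{eq:shift} and \eqref{eq:growth},
\[
|S^\cA|\le|S|/4+M(|\cA|+|\cB|),\qquad|S_T|\le M(|S|+|\cB|).
\]
With $\theta=1/M$ and $\gamma=1/(4M^2)$, it follows that
\[
\theta|S^\cA|+\gamma|S_T|\le\theta|S|/2+|\cA|+2|\cB|.
\]
By \eqref{eq:animals}, the left side of \eqref{eq:round} is at most
\[
e^{\theta|S|/2}\,(1+e\delta)^{|\cC|}\,\EE\,e^{2|\cB|}\le\exp\big((\theta/2+C\delta+Cp)|S|\big).
\]
Here $\delta$ and $p$ are exponentially small in $t$, whereas $\theta$ is only polynomially small. Fix $t$ so large that $C\delta+Cp\le\theta/4$.
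\end{proof}

It remains to run this process inside the linear program, until the set of visited sites becomes too large.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a feasible point $(\nu_U)$ of \eqref{eq:lp}. Let $b$ be the smallest nonnegative number such that
\begin{equation}\label{eq:best}
|\nu_U(g)-\mu(g)|\le b\,\|g\|_\infty\,e^{\theta|S|-\gamma(k-|U|)}
\end{equation}
for all $U\in\cF_k$, all $S\subseteq U$ and all $g$ supported on $S$. It is finite, since $2e^{\gamma k}$ has this property. We show that $b\le8/\theta$.

The left side of \eqref{eq:best} vanishes if $S$ is empty. So fix $U,S,g$ with $S\ne\emptyset$. Run the process $(g_u,S_u)$, put $U_u=U\cup S_u$, and let $\tau$ be the first time at which $|U_u|>k$. Only neighbors of existing sites are ever added, so $U_u\in\cF_k$ for $u<\tau$. Define
\[
\xi_u=\nu_{U_u}(g_u)\quad\text{for }u<\tau,\qquad\xi_u=\nu_{U_{\tau-}}(g_\tau)\quad\text{for }u\ge\tau.
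\]
The second expression makes sense because $g_\tau$ is supported on $\overline{U_{\tau-}}$.

By consistency, a ring at $i\in S_{u-}$ at a time $u\le\tau$ changes $\xi$ by $\nu_{U_{u-}}(P_ig_{u-}-g_{u-})$. The sum of these quantities over $i\in S_{u-}$ is $\nu_{U_{u-}}(\cL g_{u-})$, which is zero by stationarity. The process $\xi$ is bounded by $\|g\|_\infty$ and jumps at rate at most $k$, so it is a martingale. Hence
\[
\nu_U(g)-\mu(g)=\EE[\xi_T-\mu(g)].
\]

If $\tau\le T$, then $|S_T|>k-|U|$, and so
\[
|\xi_T-\mu(g)|\le2\|g\|_\infty\le2\|g\|_\infty\,e^{\gamma|S_T|-\gamma(k-|U|)}.
\]
If $\tau>T$, then $\xi_T-\mu(g)=\sum_\cA\big(\nu_{U_T}(g^\cA)-\mu(g^\cA)\big)$, with the decomposition of Lemma~\ref{lem:round}. Applying \eqref{eq:best} to each term and using $|U_T|\le|U|+|S_T|$, we get
\[
|\xi_T-\mu(g)|\le b\,\|g\|_\infty\,e^{\gamma|S_T|-\gamma(k-|U|)}\sum_\cA\lambda_\cA e^{\theta|S^\cA|}.
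\]
Combine the two cases using $\sum_\cA\lambda_\cA\ge1$, and take expectations. By \eqref{eq:round} and $|S|\ge1$,
\[
|\nu_U(g)-\mu(g)|\le(2+b)\,e^{-\theta/4}\,\|g\|_\infty\,e^{\theta|S|-\gamma(k-|U|)}.
\]
By minimality, $b\le(2+b)e^{-\theta/4}$. Therefore $b\le2/(e^{\theta/4}-1)\le8/\theta$.

Taking $U=S=B$ in \eqref{eq:best} gives
\[
|\nu_B(f)-\mu(f)|\le\frac8\theta\,\|f\|_\infty\,e^{(\theta+\gamma)|B|-\gamma k}
\]
for every feasible point, which is the claimed bound. For $\|f\|_\infty\le1$ the gap is at most $\eps$ at some level $k=O(|B|+\log(1/\eps))$, and the program at that level has size $e^{O(k)}$.
\end{proof}

Lemma~\ref{lem:round} also gives exponential ergodicity in continuous time.

\begin{corollary}\label{cor:ergodic}
Under weak spatial mixing, for $V$ finite or infinite, every $f$ supported on a finite nonempty set $B$ satisfies
\[
\|e^{s\cL}f-\mu(f)\|_\infty\le\|f\|_\infty\,e^{C|B|-cs}\qquad\text{for all }s\ge0.
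\]
In particular, $\mu$ is the only stationary measure of the Glauber dynamics.
\end{corollary}
\begin{proof}
Let $b_j$ be the smallest number such that $\|e^{jT\cL}g-\mu(g)\|_\infty\le b_j\|g\|_\infty e^{\theta|S|}$ for all finite $S$ and all $g$ supported on $S$. Then $b_0\le2$. The graphical construction of the dynamics gives $e^{T\cL}g=\EE\,g_T$, so
\[
e^{(j+1)T\cL}g-\mu(g)=\EE\sum_\cA\big(e^{jT\cL}g^\cA-\mu(g^\cA)\big).
\]
By \eqref{eq:round}, $b_{j+1}\le e^{-\theta/4}b_j$. Times between multiples of $T$ are covered because the semigroup contracts the supremum norm.
\end{proof}

\end{document}
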